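\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fsp}{{\mathfrak{sp}}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\hf}{{\hat f}}
\newcommand{\vep}{\varepsilon}

\title[Simplicity of the Weil--Petersson spectrum]
{Simplicity of Lyapunov spectra:\\ the Weil--Petersson geodesic flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

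\begin{document}

\begin{abstract}
We prove that the Lyapunov exponents of the Weil--Petersson geodesic flow have multiplicity~$1$, on the moduli space of Riemann surfaces of any genus and with any number of punctures. This is the counterpart for the Weil--Petersson metric of the Zorich--Kontsevich conjecture on the Teichm\"uller flow. The proof rests on a new criterion: a non-uniformly hyperbolic analytic flow with a multiple exponent must preserve a non-trivial piecewise analytic structure. The criterion requires no Markov structure, no fiber bunching and no holonomies.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction and statements}

Let $\varphi^t$ be the flow of a nowhere vanishing real analytic vector field on a manifold $M$ of dimension $2n+1$. The manifold need not be compact, and some orbits may leave it in finite time. We suppose that almost every orbit is defined for all times, and that there is an ergodic invariant probability $\mu$ with smooth positive density. The derivative of the flow is a linear cocycle on the quotient $V$ of $TM$ by the flow direction. We suppose that it preserves an analytic symplectic form $\omega$, as is the case for geodesic flows.

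Under the usual integrability condition, the theorem of Oseledets assigns to this cocycle \emph{Lyapunov exponents}
$$
\lambda_1\ge\cdots\ge\lambda_n\ge-\lambda_n\ge\cdots\ge-\lambda_1 .
$$
The spectrum is \emph{simple} if all these inequalities are strict. We shall give a sufficient condition for simplicity and verify it for the Weil--Petersson flow. First we describe the flows to which the condition applies.

\subsection{Tame hyperbolic flows}

Let $f=\varphi^1$.

\begin{definition}\label{d.tame}
The flow is \emph{tame hyperbolic} if the following hold.
\begin{itemize}
\item[(a)] The map $f$ is ergodic, it satisfies the conditions of Katok, Strelcyn~\cite{KS} for smooth maps with singularities, and $\lambda_n>0$.
\item[(b)] There are a measurable family of analytic embeddings $\chi_z$ of the unit ball of $\RR^{2n}$, transverse to the flow and with $\chi_z(0)=z$, and a function $\eta:M\to(0,1]$ with $\log\eta\in L^1(\mu)$, such that $D\chi_z(0):\RR^{2n}\to V_z$ and its inverse have norm at most $1/\eta(z)$. In these charts, the Poincar\'e maps from $z$ to $f^{\pm1}(z)$ extend to holomorphic maps from the complex ball of radius $\eta(z)$ to the complex unit ball.
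\end{itemize}
\end{definition}

When $M$ is compact, (b) and the conditions of \cite{KS} are automatic.

\subsection{Piecewise analytic subbundles}

A \emph{tensor bundle} is a bundle associated to $V$ by a rational representation of $\operatorname{GL}(2n,\RR)$. Unless stated otherwise, subbundles are measurable and defined almost everywhere, and \emph{invariant} means invariant under the flow. A subbundle is \emph{piecewise analytic} if $M$ is covered, up to measure zero, by countably many measurable sets on each of which it coincides with an analytic subbundle defined on some open set.

\begin{definition}
The flow is \emph{Zariski dense} if every piecewise analytic invariant subbundle $D$ of a tensor bundle is such that $D(z)$ is preserved by the Lie algebra $\fsp(V_z)$ for almost every $z$.
\end{definition}

\subsection{The Weil--Petersson flow}

Let $\cT$ be the Teichm\"uller space of surfaces of genus $g$ with $\nu$ punctures. Its complex dimension is $m=3g-3+\nu\ge1$. The Weil--Petersson metric on $\cT$ is real analytic, negatively curved and incomplete. Fix a torsion free subgroup $\Gamma$ of finite index in the mapping class group. Let $\varphi^t$ be the geodesic flow on $M=T^1(\cT/\Gamma)$ and $\mu$ be the normalized Liouville measure, so that $n=2m-1$. Burns, Masur, Wilkinson~\cite{BMW} proved that this flow is ergodic, and even Bernoulli, and that its exponents are finite and non-zero. The exponents do not depend on $\Gamma$.

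\subsection{Statement of main results}

\begin{maintheorem}\label{t.wp}
For all $g$ and $\nu$ with $3g-3+\nu\ge1$, the Weil--Petersson geodesic flow has simple Lyapunov spectrum:
$$
\lambda_1>\lambda_2>\cdots>\lambda_{6g-7+2\nu}>0 .
$$
\end{maintheorem}

This is a consequence of the next two results.

\begin{maintheorem}\label{t.criterion}
If a tame hyperbolic flow is Zariski dense then its Lyapunov spectrum is simple.
\end{maintheorem}

\begin{maintheorem}\label{t.dense}
If $m\ge2$ then the Weil--Petersson geodesic flow is tame hyperbolic and Zariski dense.
\end{maintheorem}

For independent random matrices, Zariski density implies simplicity by the work of Guivarc'h, Raugi~\cite{GR} and Gol'dsheid, Margulis~\cite{GM}. Bonatti, Viana~\cite{BoV} and Avila, Viana~\cite{AV1} gave criteria, in terms of pinching and twisting, for cocycles over Markov maps that admit stable and unstable holonomies. These led to the proof in \cite{AV2} of the Zorich--Kontsevich conjecture on the Teichm\"uller flow. They were extended to non-uniformly hyperbolic base dynamics by Backes, Poletti, Varandas~\cite{BPV} and Marin, Obata, Poletti~\cite{MOP}, with holonomies supplied by fiber bunching. Mitsutani~\cite{Mi} obtained simplicity for the geodesic flows of generic $1/4$-pinched metrics.

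These results do not reach the Weil--Petersson flow. The metric is given, so it cannot be perturbed. Its curvature is unbounded below and, for $m\ge2$, is not bounded away from zero, so no bunching is available. To our knowledge, no gap between two of its positive exponents was known before.

\subsection{Outline of the proof}

Suppose some exponent is multiple. Using a theorem of Ledrappier~\cite{Le}, we find a subbundle $P$ of a tensor bundle that is analytic along unstable manifolds and satisfies linear relations whose coefficients are analytic along stable manifolds. The main point of Theorem~\ref{t.criterion} is that the bundle of \emph{all} such relations is piecewise analytic (Proposition~\ref{p.relations}). This is akin to the regularity lemma of Journ\'e~\cite{Jo} and its non-uniform version by de la Llave~\cite{Ll}, except that each of the two objects is known to be regular along one lamination only. A dimension count, in the manner of the auxiliary polynomials of transcendence theory, yields smoothness. An estimate for plurisubharmonic functions then shows that the Taylor series converge.

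Theorem~\ref{t.dense} exploits the incompleteness of the metric. Wolpert~\cite{Wo} showed that geodesics with large Dehn twisting converge to paths that bounce off the boundary strata. In Section~\ref{s.stratum} we compute the passage near a stratum. A geodesic with small angular momentum $L$, and momentum $p$ along the stratum, twists by about
$$
c\,(1-|p|^2)^{1/3}\,L^{-2/3}.
$$
For $m=1$, related estimates appear in Burns, Masur, Matheus, Wilkinson~\cite{BMMW}.

Let $G$ be the group that preserves all piecewise analytic invariant subbundles. In Sections~\ref{s.group} and~\ref{s.proof} we use three features of the passage. The exponent $2/3$ is not an integer, and this implies that $G$ is reductive. The derivative of the passage has just one large singular value, and this gives a full symplectic factor of $G$. Finally, the coefficient has a critical point at $p=0$ which is non-degenerate in $p$, and this forces the factor to be the whole group.

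\section{Preliminary observations}

In this section and the next, the flow is tame hyperbolic. By the stable and unstable manifolds $W^s(z)$ and $W^u(z)$ we mean the weak ones, or their traces on a transversal. Invariant objects are read in transverse coordinates. A \emph{natural bundle} is a tensor bundle, or a bundle of jets along transversals of sections of a tensor bundle.

\subsection{Blocks}

We recall what we need from Pesin theory~\cite{KS}. By Definition~\ref{d.tame}(b), the Poincar\'e maps in Lyapunov charts are holomorphic and close to linear on complex balls, so the graph transform may be performed over $\CC$. Hence every set of positive measure contains a \emph{block}. This is a compact set $\Lambda$ of positive measure, in a flow box with transverse coordinates $(x,y)\in\RR^n\times\RR^n$, with the following properties.

\begin{itemize}
\item[(B1)] The local unstable and stable manifolds of $z\in\Lambda$ are the real parts of closed complex discs $\cW^u(z)$ and $\cW^s(z)$, which vary continuously with $z$. They are holomorphic graphs with small slope over balls of a fixed radius, centered at the $x$-coordinate and the $y$-coordinate of $z$, respectively. This radius may be taken arbitrarily small, and the diameter of $\Lambda$ is much smaller than it. The tangent spaces at $z$ are H\"older functions of $z$.

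\item[(B2)] Let $\hf=f^\tau$ be the first return map to $\Lambda$. The Poincar\'e map from $z$ to $\hf(z)$ contracts $\cW^s(z)$ by a factor at least $2$, and sends it into the half-size disc $\frac12\cW^s(\hf(z))$. It is holomorphic on the $e^{-C\tau(z)}$-neighborhood of $\cW^s(z)$, where its derivative and the inverse of the derivative are bounded by $e^{C\tau(z)}$. The same holds for $\hf^{-1}$ and the unstable discs.

\item[(B3)] The two laminations by real discs are absolutely continuous, with bounded Jacobians.
\end{itemize}

For (B2) one passes to a subset on which the return time is large. H\"older continuity holds, as usual, because two points of $\Lambda$ at distance $\delta$ remain in the same Lyapunov charts for a time $c\log(1/\delta)$. The function $\tau$ is integrable. By Cauchy's estimates, the action of the maps in (B2) on any natural bundle, and its inverse, are bounded by $e^{C\tau}$.

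We also use the measurable partitions $\xi^s$ and $\xi^u$ of Ledrappier, Strelcyn \cite[Part~III]{KS}. They are subordinate to the strong stable and strong unstable manifolds, and their conditional measures are equivalent to volume. The partitions $f^j\xi^s$ and $f^{-j}\xi^u$ increase to the partition into points as $j\to+\infty$.

\subsection{Continuation along invariant manifolds}

A subbundle is \emph{analytic along unstable manifolds} if, for almost every $z$, it agrees at $z$ and at almost every nearby point of $W^u(z)$ with an analytic subbundle over a neighborhood of $z$ in $W^u(z)$. If it is also invariant then, by (B2) and recurrence, it extends holomorphically to the whole disc $\cW^u(z)$ for almost every $z$ in any block. All statements in this section have duals, obtained by reversing time.

A piecewise analytic subbundle $D$ has a germ $D_z$ at almost every point: the unique analytic germ that agrees with $D$ on a set of density $1$ at $z$. If $D$ is invariant then so is the family of germs.

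\begin{lemma}\label{l.hopf}
Let $D$ be invariant and piecewise analytic. For almost every $w$, the germ $D_w$ continues analytically along $W^u(w)$, and the continuation equals $D_z$ at almost every $z\in W^u(w)$. Moreover, every point of $W^u(w)$ lies in a disc of $W^u(w)$ which is approximated, in the $C^1$ sense, by positive measure families of unstable discs on which $D$ agrees almost everywhere with this continuation.
\end{lemma}

\begin{proof}
Choose finitely many disjoint compact sets, with total measure greater than $1/2$, on each of which the germs come from a single analytic subbundle. Let $w$ and $z$ be typical points of one strong unstable manifold. There are arbitrarily large $j$ for which $f^{-j}(w)$ and $f^{-j}(z)$ both belong to the union of these sets. For large $j$ they belong to the same set, and any given compact piece of the leaf is mapped into the domain of the corresponding analytic subbundle. Applying $f^j$ gives the first claim. For the second, take a block inside one of the compact sets, with discs contained in that domain, and a large $j$ such that $f^{-j}(w)$ is a density point of the block. Then use the $f^j$-images of the discs through nearby points of the block.
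\end{proof}

\subsection{The top Oseledets subbundle}

We use the following theorem of Ledrappier~\cite{Le}; see also \cite{AV3}. Consider a linear cocycle over an invertible probability preserving map $\theta$, such that the logarithms of the norms of the matrices and their inverses are integrable. Suppose it is measurable for a generating $\sigma$-algebra $\mathcal B$ with $\theta^{-1}\mathcal B\subset\mathcal B$, and that all its exponents are equal. Then every invariant lift of the measure to the projective bundle has a $\mathcal B$-measurable disintegration. Passing to an exterior power, every invariant subbundle is $\mathcal B$-measurable. The next lemma applies this in the same way as Eskin, Mirzakhani~\cite{EM}.

\begin{lemma}\label{l.top}
Let $T$ be the Oseledets subbundle of a tensor bundle corresponding to its largest exponent. Every invariant subbundle $P\subset T$ is analytic along unstable manifolds.
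\end{lemma}

\begin{proof}
Let $\lambda$ be that exponent, and let $A$ be the cocycle, written in the Lyapunov charts along the backward orbit of $z$. For $z'$ in the local complex unstable manifold of $z$, put
$$
H_{z,z'}=\lim_{j\to\infty}A^j(f^{-j}(z'))\,A^{-j}(z)\mid T(z).
$$
The two factors have norms $O(e^{(\lambda+\delta)j})$ and $O(e^{(-\lambda+\delta)j})$, where $\delta>0$ is as small as we like. The distance between $f^{-j}(z)$ and $f^{-j}(z')$ is $O(e^{-\lambda_nj/2})$. So consecutive terms differ by an exponentially small amount, and the limit is holomorphic in $z'$. The maps $H_{z,z'}$ commute with the cocycle. Hence they are injective, their images contract backwards at the top rate, and they send $T(z)$ onto $T(z')$ when $z'$ is a regular point. They extend by invariance to the global leaves and satisfy $H_{z',z''}H_{z,z'}=H_{z,z''}$.

Choose a measurable frame of $T$ that is $H$-invariant on each element of $\xi^u$. In this frame the cocycle over $f^{-1}$ is constant on the elements of $\xi^u$. Induce on a positive measure union of elements on which the frame and its inverse are uniformly bounded. The induced cocycle is integrable, is constant on the elements, and has a single exponent. By Ledrappier's theorem, $P$ is almost everywhere constant on each element, in this frame. That is, $P(z')=H_{z,z'}P(z)$.
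\end{proof}

\subsection{Analytic relations}

Let $P$ be an invariant subbundle of a natural bundle $\cE$. A \emph{relation} at $z$ is a germ of analytic section of $\cE^*$ along $W^s(z)$ that annihilates $P$ almost everywhere. Let $R_P(z)$ be the space of values at $z$ of such germs, and $D_P(z)\subset\cE_z$ be its annihilator.

The family $R_P$ is invariant. It is measurable, since the relations with a given domain and a given bound form a compact set. So it has constant rank. Choosing relations whose values form a basis of $R_P(z)$, we see that $R_P$ is analytic along stable manifolds and that $P\subset D_P$.

We now show that an approximate relation is close to a true one.

\begin{lemma}\label{l.approx}
Given $P$ and a block $\Lambda$, there is $C_0$ such that the following holds for every $K\ge1$, every measurable $\Lambda'\subset\Lambda$, almost every $z\in\Lambda'$, and all sufficiently small $\vep$. Let $\psi$ be a holomorphic section of $\cE^*$ on the $\vep$-neighborhood of $z$ in $\cW^s(z)$. Suppose $\|\psi\|\le1$, and $\|\psi\mid P\|\le\vep^K$ at almost every real point of that neighborhood that comes from $\Lambda'$. Then
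$$
\operatorname{dist}\big(\psi(z),R_P(z)\big)\le\vep^{K-C_0}.
$$
\end{lemma}

\begin{proof}
The distance is $d=\|\psi(z)\mid D_P\|$, and we may assume $d\ge\vep^K$. Let $z_j=\hf^{-j}(z)$. By (B2), the pull-back $\psi_j$ of $\psi$ is defined on all of $\cW^s(z_j)$ for $j\ge j_0$, where $j_0=\log_2(1/\vep)+O(1)$. Let $a_j$ and $a_j'$ be the suprema of $\|\psi_j\mid D_P\|$ on this disc and on the half-size disc. By (B2) and the ergodic theorem,
\begin{equation}\label{e.aj}
e^{-Cj}d\le a_j'\le a_j\le e^{Cj}
\quad\text{and}\quad a_{j+1}\le e^{C\tau(z_{j+1})}a_j' .
\end{equation}
Therefore the sum of the non-negative numbers $\log(a_j/a_j')$ over $j_0\le j<2j_0$ is at most $C_Kj_0$. So $a_j'\ge e^{-2C_K}a_j$ for at least half of these $j$.

For $w\in\Lambda$, consider the holomorphic sections $\phi$ of $D_P^*$ on the interior of $\cW^s(w)$ whose norm is at most $1$ and reaches $e^{-2C_K}$ on the half-size disc. Let $\gamma(w)$ be the infimum, over such $\phi$, of the integral of $\|\phi\mid P\|$ on the real half-size disc, with respect to the conditional measure on $\xi^s(w)$. By Montel's theorem the infimum is attained. If it were zero, a local lift of the minimizer to $\cE^*$ would be a relation that does not annihilate $D_P$, which is absurd. So $\gamma>0$ almost everywhere. By the ergodic theorem there is $\gamma_0>0$ such that, when $\vep$ is small, $\gamma(z_j)\ge\gamma_0$ for more than half of the $j\in[j_0,2j_0)$.

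Fix $j$ with both properties and take $\phi=\psi_j/a_j$. By the martingale convergence theorem for the iterates of $\xi^s$, the part of $\xi^s(z_j)$ that is not mapped into $\Lambda'$ has conditional measure $o(1)$ as $j\to\infty$. Using \eqref{e.aj},
$$
\gamma_0\le e^{Cj}\vep^K/a_j+o(1)\le e^{4Cj_0}\vep^K/d+o(1).
$$
The lemma follows, since $C$ depends on neither $K$ nor $\Lambda'$.
\end{proof}

\section{Multiple exponents and analytic structures}

The goal of this section is

\begin{proposition}\label{p.relations}
Let $P$ be an invariant subbundle of a tensor bundle. If $P$ is analytic along unstable manifolds then $R_P$ is piecewise analytic.
\end{proposition}

Let us first deduce the criterion from it.

\begin{proof}[Proof of Theorem~\ref{t.criterion}]
Suppose some Oseledets subbundle $E\subset V$ with positive exponent has rank at least $2$. Apply the normal form of Arnold, Cong, Oseledets~\cite{ACO} to the return map to a measurable cross-section. It says that the cocycle on $E$ preserves a non-zero proper subbundle, or permutes the factors of a non-trivial direct sum decomposition, or preserves a conformal structure. In each case $\Sym^2E$ has a non-zero proper invariant subbundle.

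Let $E'$ be the sum of the Oseledets subbundles with larger exponents, $a$ be its rank, and $\cE=\Sym^2(\Lambda^{a+1}V)$. The top Oseledets subbundle of $\cE$ is $T=\Sym^2(\Lambda^aE'\wedge E)$, which is the tensor product of $\Sym^2E$ with a line bundle. So there is a non-zero proper invariant subbundle $P\subset T$. Let $T'$ be the sum of the other Oseledets subbundles of $\cE$.

By Lemma~\ref{l.top}, $P$ is analytic along unstable manifolds. The annihilator of $P\oplus T'$ lies in the top Oseledets subbundle of $\cE^*$ for the reversed flow. So it is analytic along stable manifolds, and hence it is contained in $R_P$. Thus $P\subset D_P\subset P\oplus T'$, and so $D_P\cap T=P$.

By Proposition~\ref{p.relations} and Zariski density, $D_P$ is preserved by $\fsp(V)$. This algebra contains $\mathfrak{gl}(E)$, acting by duality on the opposite Oseledets subbundle and trivially on the other ones. The latter preserves $T$, and therefore $P$. This contradicts the irreducibility of $\Sym^2E$ under $\mathfrak{gl}(E)$.
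\end{proof}

Call a subbundle \emph{piecewise smooth} if, for every $l$, it agrees with a $C^l$ subbundle on each of countably many sets that cover $M$ up to measure zero. Proposition~\ref{p.relations} follows from Lemmas~\ref{l.smooth} and~\ref{l.analytic}.

\subsection{Smoothness}

\begin{lemma}\label{l.smooth}
Under the hypothesis of Proposition~\ref{p.relations}, $R_P$ is piecewise smooth.
\end{lemma}

\begin{proof}
We may assume the rank $e$ of $R_P$ is positive. The subbundle $P\wedge\Lambda^{e-1}\cE$ of $\Lambda^e\cE$ is also analytic along unstable manifolds. An $e$-form is a relation for it exactly when all its contractions with $(e-1)$-vectors are relations for $P$. So its bundle of relations is the line bundle $\Lambda^eR_P$. Thus we may assume $e=1$.

Let $N$ be the rank of $\cE$. Choose a block such that, on the stable discs, $R_P$ is spanned by a uniformly bounded holomorphic covector $q=(1,q_2,\dots,q_N)$ and, on the unstable discs, $P$ has holomorphic frames that are uniformly bounded and uniformly independent. Let $\Omega\subset\RR^{2n}$ be the projection of the block to the transversal.

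\smallskip
\emph{Step 1: polynomial approximate relations.} We claim that there is $\alpha>0$ and, for every $K$, there are $k$ and $C$ with the following property. Let $\cC$ be a cube of small side $\vep$, at least half of whose volume is in $\Omega$. Then there is a polynomial covector $\psi$ of degree at most $2k$ such that
\begin{equation}\label{e.poly}
\sup_{\cC}\|\psi\|=1\quad\text{and}\quad
\|\psi\mid P\|\le C\vep^{\alpha K}\ \text{ almost everywhere on }\Omega\cap3\cC .
\end{equation}

Let $\alpha\le1/2$ be a H\"older exponent in (B1). Take affine coordinates $(x,y)$ whose axes are the unstable and stable directions at a point of $\Omega\cap\cC$, and rescale them by $1/\vep$. The unstable discs through $\Omega\cap3\cC$ contain graphs $y=h(x)$ with $h$ holomorphic and uniformly bounded on $|x|\le\vep^{-\alpha}$, and similarly for the stable discs.

Let $d(k)=\binom{k+n}{n}$. The covectors $\psi$ of degree at most $k$ in $x$ and at most $k$ in $y$ form a space of dimension $Nd(k)^2$. Let $\psi$ have norm $1$ in this space. Restrict one of its components to one of the graphs, and multiply it by a bounded holomorphic function. The result is $O(\vep^{-\alpha k})$ on a ball of radius $\vep^{-\alpha}$. Hence:
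\begin{itemize}
\item[($*$)] on bounded sets, it differs from its Taylor polynomial of degree $k+K$ by $O(\vep^{\alpha K})$.
\end{itemize}

The $x$-coordinates of the points of $\Omega\cap\cC$ fill a set whose measure is bounded from below. So we may choose $d(k+K)$ typical points of $\Omega\cap\cC$ whose $x$-coordinates $x_i$ are nodes of interpolation in degree $k+K$, with determinant bounded away from zero. On the stable disc through each of these points, we require that the Taylor polynomials of degree $k+K$ of the functions $\psi_j-q_j\psi_1$, $2\le j\le N$, vanish. These are $(N-1)\,d(k+K)^2$ linear conditions. For large $k$ this is less than $Nd(k)^2$, so there is a solution $\psi$ of norm $1$. By ($*$), we have $\psi=\psi_1q+O(\vep^{\alpha K})$ on bounded parts of the chosen discs.

By (B3), almost every unstable disc through $\Omega\cap3\cC$ meets the chosen discs at points where $q$ annihilates $P$. The $x$-coordinates of these points are $x_i+O(\vep^\alpha)$. Along such a disc, the pairing of $\psi$ with a vector of the frame of $P$ is $O(\vep^{\alpha K})$ at these nodes. By ($*$) and interpolation, it is $O(\vep^{\alpha K})$ on bounded sets. This proves \eqref{e.poly}.

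\smallskip
\emph{Step 2: Taylor expansions.} Fix $l$, and put $b=4(l+1)$ and $K'=b(l+1)+1$. Apply Step~1 to the dyadic cubes, with $K$ large, and let $\psi_\cC$ be the resulting covectors. By Lemma~\ref{l.approx}, $\Omega$ is exhausted by subsets $\Omega'$ such that
$$
\operatorname{dist}(\psi_\cC,\RR q)\le\vep^{K'}
\ \text{ almost everywhere on }\Omega'\cap2\cC
$$
whenever $\cC$ is small enough. By the Remez inequality, the proportion of $\cC$ on which $\|\psi_\cC\|<\vep$ is $O(\vep^{1/2k})$. This is summable over dyadic $\vep$. So, by the Borel--Cantelli lemma, almost every $z\in\Omega'$ satisfies $\|\psi_\cC(z)\|\ge\vep$ for all small dyadic cubes $\cC$ that contain it.

For such $z$ and $\cC$, divide $\psi_\cC$ by its first component. The quotient is holomorphic and bounded on a complex ball of radius $c\vep^2$ around $z$, and it differs from $q$ by $O(\vep^{K'-1})$ at almost all points of $\Omega'$ in that ball. Let $\delta=\vep^b$. On $\Omega'\cap B(z,\delta)$, its Taylor polynomial of degree $l$ approximates $q$ up to
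$$
O\big(\vep^{(b-2)(l+1)}+\vep^{K'-1}\big)=O(\delta^{l+1/2}).
$$
The radii $\delta$ form a geometric sequence. If $z$ is a density point of $\Omega'$, the coefficients of degree $j$ of consecutive polynomials differ by $O(\delta^{l+1/2-j})$. So the polynomials converge, and $q$ is approximately differentiable of order $l$ at $z$.

By Liu, Tai~\cite{LT}, a function that is approximately differentiable of order $l$ almost everywhere agrees with a $C^l$ function outside a set of arbitrarily small measure. The lemma follows, by invariance and ergodicity.
\end{proof}

\subsection{Analyticity}

\begin{lemma}\label{l.analytic}
Every piecewise smooth invariant subbundle $D$ of a tensor bundle is piecewise analytic.
\end{lemma}

\begin{proof}
At almost every point $D$ has a formal Taylor series, taken from the $C^l$ subbundles that agree with it on a set of density $1$. The family of these series is invariant.

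\smallskip
\emph{Step 1: the coefficients are analytic along leaves.} The $k$-jets of formal sections of $D$ form an invariant subbundle $J^kD$ of a natural bundle, which is piecewise smooth. Take a block inside a set on which $J^kD$ agrees with a subbundle of high differentiability. Apply Lemma~\ref{l.approx} to Taylor polynomials, of degree greater than $C_0$, of sections of the annihilator of that subbundle, and let $\vep\to0$. (The block, and so $C_0$, may be fixed first, and the pieces of high differentiability taken as the sets $\Lambda'$.) It follows that $R_{J^kD}$ is the whole annihilator of $J^kD$. So $J^kD$ is analytic along stable manifolds and, by symmetry, along unstable manifolds.

Choose a block $\Lambda$ on whose discs $D$ stays in a small ball of an affine chart of the Grassmannian. Let $\phi_c$ be the Taylor coefficients of $D$ in that chart, where $c$ is a multi-index. By (B2) and invariance, each $\phi_c$ extends holomorphically to $\cW^s(z)$ and $\cW^u(z)$, for almost every $z\in\Lambda$. The derivatives of the coefficients along a disc are those prescribed by the formal series, because this is so at almost every real point.

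\smallskip
\emph{Step 2: typical points are almost extremal.} Fix $B\ge1$ and put
$$
v=\max_{1\le|c|\le B}\frac{1}{|c|}\log^+\|\phi_c\| .
$$
This function is plurisubharmonic on each disc. All constants below are independent of $B$. Let $v_s(z)$ and $v_s'(z)$ be its suprema on $\cW^s(z)$ and $\frac12\cW^s(z)$. We claim that
\begin{equation}\label{e.growth}
v_s(z)\le v_s'(\hf(z))+C\tau(z).
\end{equation}
Indeed, take a point of $\cW^s(z)$, and truncate at degree $B$ the series at its image. For large $C_1$, this polynomial stays $e^{-C_1\tau}$-close to its central value on a ball of radius $e^{-v_s'(\hf(z))-2C_1\tau}$. By (B2), its pull-back is holomorphic and bounded in the affine chart on a ball of radius $e^{-v_s'(\hf(z))-C\tau}$. Now \eqref{e.growth} follows from Cauchy's estimates.

Thus $0\le v_s-v_s'\le v_s-v_s\circ\hf^{-1}+C\tau\circ\hf^{-1}$. A coboundary that is bounded from below by an integrable function has integral zero. So $\int_\Lambda(v_s-v_s')\,d\mu\le C$. Hence there is $C_2$ such that $v_s-v_s'\le C_2$ on nine tenths of $\Lambda$.

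We use a standard consequence of the Remez inequality for plurisubharmonic functions~\cite{Br}. If such a function is non-positive on the unit ball of $\CC^n$, and is at least $-C_2$ somewhere on the half-size ball, then its $L^1$ norm on the real half-size ball is $O(C_2)$. Apply this to $v-v_s(z)$. For any $z'\in\Lambda$ on the same disc we have $v_s'(z')\le v_s(z)$. So, by (B3) and Chebyshev's inequality, there is $C_3$ such that $v(z)\ge v_s(z)-C_3$ on three quarters of $\Lambda$. The same holds for the supremum $v_u(z)$ on the unstable disc. Hence
\begin{equation}\label{e.extremal}
\max\{v_s(z),v_u(z)\}\le v(z)+C_3\quad\text{on half of }\Lambda .
\end{equation}

\smallskip
\emph{Step 3: convergence.} Change coordinates so that the unstable and stable discs of $z$ become the $x$-axis and the $y$-axis. This changes $v$ by a bounded amount. Write $c=(a,b)$ accordingly, with $|c|\le B$. Then $\phi_{a,b}(z)=\partial_y^b\phi_{a,0}(z)/b!$, so Cauchy's estimate on the stable disc gives
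$$
\|\phi_{a,b}(z)\|\le C^{|c|}e^{|a|v_s(z)} .
$$
Similarly, $\|\phi_{a,b}(z)\|\le C^{|c|}e^{|b|v_u(z)}$. Since $\min\{|a|,|b|\}\le|c|/2$, we get
$$
v(z)\le C+\tfrac12\max\{v_s(z),v_u(z)\}.
$$
Together with \eqref{e.extremal}, this gives $v\le2C+C_3$ on half of $\Lambda$. Since $v$ increases with $B$, the Taylor series converges on a set of positive measure.

Let $z$ be a typical point of that set, and $D_z$ be the sum of the series. Along $W^u(z)$, the functions $\phi_c$ and the Taylor coefficients of $D_z$ are analytic and have the same expansions at $z$. So they agree near $z$. The same argument then applies along $W^s(z')$, for almost every $z'\in\Lambda$ on $W^u(z)$ near $z$. By (B3), $D=D_z$ on a set of positive measure. The iterates of this set cover almost all of $M$.
\end{proof}

\section{Geodesics near a boundary stratum}\label{s.stratum}

From now on $\varphi^t$ is the Weil--Petersson flow and $m\ge2$. The \emph{flip} is the map $v\mapsto-v$. Vectors $\xi\in V$ are identified with normal Jacobi fields $J$, and we put $Q(\xi)=\langle J,J'\rangle$. We use the following facts from \cite{BMW}.

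\begin{itemize}
\item[(W1)] Condition (a) of Definition~\ref{d.tame} holds.
\item[(W2)] Let $\delta(v)$ be the distance to the boundary of $\cT$ from the geodesic segment of length $4$ centered at $v$. The measure of $\{\delta<\vep\}$ is bounded by a positive power of $\vep$. The following quantities are $O(\delta(v)^{-\beta})$, for some $\beta$: the inverse of the injectivity radius, the ratios of the Teichm\"uller and Weil--Petersson norms, and the derivative of the flow between any two times in $[-1,1]$.
\item[(W3)] For almost every $w$, the manifold $W^u(w)$ lifts to the gradient field of a smooth Busemann function defined on all of $\cT$.
\end{itemize}

Regarding (W3), recall that the completion of $\cT$ is a CAT(0) space in which a geodesic starting in $\cT$ can meet the boundary only at its endpoint \cite{DW,Wo,Ya}. So from every point of $\cT$ there is a ray in $\cT$ asymptotic to a given one. For a typical ray the approach is exponential, since the distance contracts at every passage through a fixed compact set.

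By the Riccati equation and negative curvature, over any compact subset of $\cT$ the tangent spaces of these unstable manifolds are graphs $J'=UJ$ with $c\le U\le C$. In particular,
\begin{equation}\label{e.cone}
Q(\xi)\ge c\|\xi\|^2\ \text{ on unstable manifolds,}\qquad
Q(\xi)\le-c\|\xi\|^2\ \text{ on stable manifolds.}
\end{equation}

\subsection{Holomorphic extension of the metric}

For $X\in\cT$ and $X'$ in the conjugate space $\overline\cT$, let $\sigma(X,X')$ be the projective structure on $X$ given by quasi-Fuchsian uniformization. Fix $X'_0$. The difference $\sigma(X,X')-\sigma(X,X'_0)$ is a cotangent vector at $X$. It is holomorphic in $(X,X')$, and bounded in the Teichm\"uller norm by Nehari's theorem. McMullen~\cite{Mc} proved that the exterior derivative of its restriction to the diagonal is a constant multiple of the Weil--Petersson form. Differentiating in $X'$, and recalling that the Teichm\"uller metric is the Kobayashi metric, we obtain:

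\begin{itemize}
\item[(W4)] The Weil--Petersson metric is the restriction to the diagonal of a holomorphic bilinear form on $\cT\times\overline\cT$, which is bounded with respect to the Teichm\"uller norms.
\end{itemize}

\begin{lemma}\label{l.tame}
The flow is tame hyperbolic.
\end{lemma}

\begin{proof}
Use Bers coordinates, as in \cite{BMW}. By (W2) and (W4), along the orbit of $v$ for times in $[-1,1]$ the geodesic vector field is holomorphic, and bounded by a power of $1/\delta(v)$, on complex balls whose radius is a power of $\delta(v)$. The linearized flow is also bounded by a power of $1/\delta(v)$. By variation of constants, a complex solution that starts within a sufficiently high power of $\delta(v)$ remains in those balls. This gives Definition~\ref{d.tame}(b), with $\eta$ a constant multiple of a power of $\delta$. Its logarithm is integrable by (W2).
\end{proof}

Fix a simple closed curve, and let $X$ be the stratum on which just this curve is pinched. It has complex dimension $m-1$ and carries its own Weil--Petersson metric $g_X$. Near a point $s_0\in X$ there are holomorphic plumbing coordinates $(e^{2\pi i\zeta},s)$. Write $\zeta=\theta+ih$. The Dehn twist is $\theta\mapsto\theta+1$, and the metric has the form
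$$
g_{11}|d\zeta|^2+2\operatorname{Re}(g_{12}\,d\zeta\,d\bar s)+g_{22}(ds,d\bar s).
$$
By Masur~\cite{Ma} and the refinements in \cite{DW,Wo,Ya}, as $h\to\infty$,
\begin{equation}\label{e.masur}
h^3g_{11}=c_0+O(h^{-1}),\qquad h^3g_{12}=O(1),\qquad g_{22}=g_X+O(h^{-1}),
\end{equation}
with $c_0>0$. Put $r=2(c_0/h)^{1/2}$, and rescale $\theta$ so that the leading term is $dr^2+r^6d\theta^2+g_X$. We take $\theta$ in $\RR/\ell\ZZ$, where translation by $\ell$ is a power of the twist that belongs to $\Gamma$. Let $p_r$, $L$, $p$ be the momenta conjugate to $r$, $\theta$, $s$, and put $u=L/r^3$.

We write $O(r^\infty)$ for a function all of whose derivatives decay faster than any power of $r$, and we use $O(L^\infty)$ in the same way.

\begin{lemma}\label{l.model}
For bounded $(p_r,u,p)$, the Hamiltonian of the geodesic flow is $H+O(r^\infty)$, where $H$ does not depend on $\theta$ and
$$
2H=(1+a)(p_r^2+u^2)+2p_r\,b_1(p)+2u\,b_2(p)+|p|^2+c(p,p).
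$$
Here $a$ and $c$ are $O(r^{3/2})$, and $b_1$ and $b_2$ are $O(r^{5/2})$. These bounds persist under any number of applications of $r\partial_r$ and $\partial_s$.
\end{lemma}

\begin{proof}
By (W4) and the Schwarz lemma, the $g_{ij}$ extend to bounded holomorphic functions of the independent variables $\zeta$, $s$, $\bar\zeta$, $\bar s$. They are periodic in $\theta$ on a strip of width comparable to $h$. So they differ from their $\theta$-averages by $O(e^{-ch})=O(r^\infty)$.

The averages satisfy \eqref{e.masur}. The averaged left hand sides of \eqref{e.masur} are also holomorphic and $O(h^3)$ on complex balls of fixed radius in the variables $(\log h,s,\bar s)$. By interpolation, all their derivatives in these variables obey the error bounds in \eqref{e.masur}, up to a factor $h^{1/4}$. Let $2H$ be the dual of the averaged metric. It is Hermitian, so its $(p_r,u)$ block is scalar. The bounds follow because $h^{-3/4}\asymp r^{3/2}$ and $h^{-3/2+1/4}\asymp r^{5/2}$.
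\end{proof}

\subsection{The passage map}

Fix a small $r_0$. The \emph{entrance} and \emph{exit sections} are the sets of unit vectors over $\{r=r_0\}$ with $\dot r<0$ and $\dot r>0$, respectively. The \emph{passage map} $S$ is the Poincar\'e map from the former to the latter. Let $Y$ be a small neighborhood of $(s_0,0)$ in $T^*X$. We denote its points by $y=(s,p)$ and its symplectic form by $\omega_Y$.

\begin{proposition}\label{p.passage}
On an open subset of each section there are $C^\infty$ coordinates $(L,\theta,y)$, with $|L|$ small, $\theta\in\RR/\ell\ZZ$ and $y\in Y$, that have the following properties.
\begin{enumerate}
\item Up to $O(L^\infty)$, the symplectic form is $dL\wedge d\theta+\omega_Y$ and the flip is $(L,\theta,s,p)\mapsto(-L,\theta,s,-p)$.
\item For $L>0$ we have $S(L,\theta,y)=(L,\,\theta+\Theta(L,y),\,\Phi(L,y))$. As $L\to0$,
$$
\Phi(L,y)\to y\quad\text{and}\quad
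L^{2/3}\Theta(L,y)\to\kappa(y)=c_1(1-|p|^2)^{1/3},
$$
together with all derivatives in $(\log L,y)$, where $c_1>0$. Moreover, $\partial_L\Phi=O(L^{-2/3})$.
\item At a point of the entrance section with $L=0$ and $p=0$, every vector $\xi=(0,\delta\theta,\delta s,\delta p)$ satisfies $Q(\xi)\le\delta p(\delta s)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the model flow.} We begin with the flow of $H$, which preserves $L$. By Lemma~\ref{l.model},
\begin{gather*}
\dot r=p_r+O(r^{3/2}),\qquad \dot p_r=3u^2/r+O(r^{1/2}),\qquad \dot u=-3u\dot r/r,\\
\dot\theta=(1+a)u/r^3+O(r^{-1/2}),\qquad \dot s=p^\sharp+O(r^{3/2}),\qquad \dot p=O(1),
\end{gather*}
where $p^\sharp$ is the vector dual to $p$. Incoming orbits with $L=0$ reach $r=0$, and the final value of $(s,p)$ is a smooth symplectic function of its value at $r=r_0$. We take this function as the coordinate $y$ on the entrance section, for all small $L$. We transfer the coordinates to the exit section by the flip.

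For $L>0$ put $p_r=\rho\tanh\sigma$ and $u=\rho/\cosh\sigma$, so that $r=(L\cosh\sigma/\rho)^{1/3}$. The equations give $\dot\rho=O(r^{1/2})$ and $\dot\sigma=3\rho/r+O(r^{1/2})$. Therefore
\begin{equation}\label{e.sigma}
\frac{d(\rho,s,p)}{d\sigma}=O(r),\qquad
\frac{d\theta}{d\sigma}=\frac{1+O(r^{3/2})}{3r^2\cosh\sigma}+O(r^{1/2}).
\end{equation}
These bounds persist under differentiation in $(\log L,\rho,s,p)$. For $e>0$, the integral of $r^e\,d\sigma$ over the part of the orbit where $r\le r_1$ is $O(r_1^e)$. The initial and final values of $\sigma$ have bounded derivatives in $(\log L,\rho)$. By Gronwall's inequality, all derivatives of $\Phi$ and $L^{2/3}\Theta$ in $(\log L,y)$ are bounded.

As $L\to0$, the part of the orbit where $r\ge r_1$ converges to orbits with $L=0$, while the rest changes $(\rho,s,p)$ by $O(r_1)$. Hence $\Phi\to y$. For bounded $\sigma$ we have $r\to0$, and so $\rho^2\to1-|p|^2$ by conservation of energy. By dominated convergence,
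$$
L^{2/3}\Theta\to\frac13(1-|p|^2)^{1/3}\int_{\RR}(\cosh\sigma)^{-5/3}\,d\sigma .
$$
The derivatives converge too, since those of the next order are bounded. Finally, the passage is symplectic, so $\omega_Y(\partial_L\Phi,\partial_y\Phi\,\cdot)=-\partial_y\Theta$. This gives $\partial_L\Phi=O(L^{-2/3})$.

\smallskip
\emph{Step 2: the true flow.} We compare the two flows by a wave operator, as in scattering theory. On incoming orbits with $|L|\le r^4$ use $r$ as time. Let $M_r$ be the model flow from level $r_0$ to level $r$. On $\{|L|\le r^4\}$ all derivatives of $M_r^{\pm1}$ are bounded by powers of $1/r$. So the pull-back under $M_r$ of the difference between the true and the model vector fields is $O(r^\infty)$. Multiply it by a cut-off function of $L/r^4$ that equals $1$ for $|L|\le r^4/2$. Let $W_r$ be the flow of the resulting field from time $r_0$ to time $r$. Then $W_r$ converges to a $C^\infty$ diffeomorphism $W_0$, and $W_r-W_0=O(r^\infty)$. We use the model coordinates composed with $W_0$ on the entrance section, and their image under the flip on the exit section.

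Consider a point whose new first coordinate is $L$, and put $r_1=|4L|^{1/4}$. If $r_0$ is small then the cut-off equals $1$ along its trajectory for $r_1\le r\le r_0$. In this range the true flow is $M_rW_r$. In particular $W_{r_1}$ is symplectic there, which gives (1).

For $r\le r_1$ the two vector fields differ by $O(L^\infty)$. By \eqref{e.sigma}, the derivatives of the model flow between any two times of the passage are bounded by powers of $1/L$. So the true passage map is the model one followed by a map of the form $\operatorname{id}+O(L^\infty)$. Extend the latter by the identity to $L\le0$, and absorb it into the exit coordinates. This gives (2).

\smallskip
\emph{Step 3: Jacobi fields.} Let $J$ be the normal Jacobi field of a vector $\xi$ as in (3). It comes from a family of geodesics that end on $X$. At level $r$, the variation of $\theta$ is $O(1)$ and the variation of $s$ is $\delta s-r\,\delta p^\sharp+O(r^2)$. Along the central geodesic, $\dot s=O(r)$ and $\dot r\to-1$. Using \eqref{e.masur},
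$$
\|J\|^2=|\delta s|^2-2r\,\delta p(\delta s)+O(r^2).
$$
So the time derivative of $\|J\|^2$ at the endpoint is $2\delta p(\delta s)$. Since the curvature is negative, $\|J\|^2$ is convex. Its derivative at the entrance section is $2Q(\xi)$, and (3) follows.
\end{proof}

Let $\Sigma^-$ and $\Sigma^+$ be the hypersurfaces $\{L=0\}$ in the entrance and exit sections. Their tangent spaces are the symplectic orthogonals of $\partial_\theta$. Subscripts denoting derivatives, we have
\begin{equation}\label{e.DS}
DS\,(a,b,w)=\big(a,\ b+\Theta_La+\Theta_yw,\ \Phi_La+\Phi_yw\big),
\end{equation}
where, as $L\to0$,
\begin{equation}\label{e.orders}
L^{5/3}\Theta_L\to-\tfrac23\kappa,\qquad L^{2/3}\Theta_y\to d\kappa,\qquad
\Phi_L=O(L^{-2/3}),\qquad\Phi_y\to\operatorname{id}.
\end{equation}
The map $S^{-1}$ has the same form, with the opposite sign of $\kappa$.

\subsection{An orthogonal hit}

\begin{lemma}\label{l.hit}
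Any full measure subset of $M$ contains a point $w$ such that $W^u(w)$ meets $Z=\{L=0,\ p=0\}\subset\Sigma^-$.
\end{lemma}

\begin{proof}
The manifold $Z$ has dimension $n$, and $Q\le0$ on its tangent spaces, by Proposition~\ref{p.passage}(3). Near a point $z_0\in Z$, write $Z$ as the zero set of a submersion to $\RR^n$. By \eqref{e.cone}, on a fixed neighborhood of $z_0$ the restriction of the submersion to any unstable manifold as in (W3) is a local diffeomorphism, with uniformly bounded inverse derivative. By (W3), these manifolds have no boundary in that neighborhood. So, for $w$ close to $z_0$, the image of $W^u(w)$ contains a ball of fixed radius around the image of $w$. If $w$ is close enough, this ball contains zero.
\end{proof}

\section{The structure group}\label{s.group}

Among all piecewise analytic invariant subbundles of tensor bundles, choose one, $D$, whose stabilizer in $\fsp(V_z)$ has the smallest dimension. Considering direct sums, we see that this stabilizer preserves every other such subbundle. It also annihilates every piecewise analytic invariant tensor field $\mathsf T$, since it preserves the line spanned by $(\mathsf T,1)$. In particular the stabilizer does not depend on the choice of $D$, and so it is invariant under the flip.

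Orbits of real algebraic actions are locally closed. So, by ergodicity, there is a subspace $D_0$ such that almost every $D(z)$ equals $D_0$ in some symplectic frame. Let $G\subset\Sp(2n,\RR)$ be the stabilizer of $D_0$, let $G^0$ be its identity component, and let $\fg$ be its Lie algebra. Zariski density means that $\fg=\fsp(2n,\RR)$. In this section we prove

\begin{proposition}\label{p.factor}
There is a non-zero $G^0$-invariant symplectic subspace $F\subset\RR^{2n}$ such that $\fg$ contains $\fsp(F)$, acting trivially on $F^\omega$.
\end{proposition}

\subsection{Passages belong to the group}

The germ $D_z$ takes values in the Zariski closure of the orbit of $D_0$, because it does so on a set of positive measure. The orbit is open in this closure. So near almost every $z$ there are analytic symplectic frames in which $D_z\equiv D_0$. By invariance, the same is true of the continuations in Lemma~\ref{l.hopf}.

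By Lemma~\ref{l.hit}, choose $w$ such that both $w$ and its flip are typical, and $W^u(w)$ contains a point $z^-=(0,\theta_0,y_0)$ with $p=0$. Its flip $z^+\in\Sigma^+$ has the same coordinates, and lies on the stable manifold of the flip of $w$. Let $D^-$ and $D^+$ be the analytic subbundles near $z^-$ and $z^+$ obtained by continuation along these two manifolds.

Fix a small box of triples $(\theta,y,\theta')$ around $(\theta_0,y_0,\theta_0)$. By \eqref{e.orders}, for every large integer $k$ the equation
\begin{equation}\label{e.turn}
\theta+\Theta(L,y)=\theta'+k\ell
\end{equation}
determines $L>0$ as a function on the box, and this function tends to zero as $k\to\infty$. Let $U_k$ be the resulting connected open set of points $(L,\theta,y)$.

\begin{lemma}\label{l.turns}
For all large $k$, the derivative $DS$ sends $D^-$ to $D^+$ on $U_k$.
\end{lemma}

\begin{proof}
Let $E$ be the tangent space of $W^u(w)$ at $z^-$. By \eqref{e.cone} and Proposition~\ref{p.passage}(3), it does not contain $\partial_\theta$. Being Lagrangian, it is therefore transverse to $\Sigma^-$. For the same reasons, $E\cap T\Sigma^-$ projects injectively onto an $(n-1)$-dimensional subspace of $T_{y_0}Y$ on which $\delta p(\delta s)$ is positive definite. The flip of this subspace is negative definite, so the two are complementary.

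Parametrize the unstable manifold near $z^-$ as $(L,\theta^-(L,a),y^-(L,a))$, and the stable manifold near $z^+$ as $(L,\theta^+(L,b),y^+(L,b))$, with $a,b\in\RR^{n-1}$. By the implicit function theorem, the equation $\Phi(L,y^-(L,a))=y^+(L,b)$ has a solution $(a,b)$ that is continuous in $L>0$ and tends to the base point as $L\to0$. Along it, $\theta^-+\Theta-\theta^+$ tends to infinity, so it takes the value $k\ell$ for every large $k$.

Thus $S$ maps some point of the unstable manifold in $U_k$ to the stable manifold. The intersection is transverse, by \eqref{e.cone}. So it persists for the families of discs in Lemma~\ref{l.hopf} and its dual. By (B3) and the invariance of $D$, the identity $DS(D^-)=D^+$ holds on a subset of $U_k$ with positive measure. By analyticity it holds on all of $U_k$.
\end{proof}

In frames in which $D^\pm\equiv D_0$, the matrix of $DS$ on $U_k$ lies in a single component of $G$. There are finitely many components. So, after restricting to an infinite set of values of $k$ and multiplying the exit frame by a constant element of $G$, we may assume that this matrix lies in $G^0$. From now on $k$ belongs to that set.

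Every $G^0$-invariant subspace $F\subset\RR^{2n}$ then defines distributions $F^\pm$ near $z^\pm$ such that $DS(F^-)=F^+$ on $U_k$. All points of $\Sigma^\pm$ considered below have coordinates in the box. Letting $k\to\infty$ in \eqref{e.DS}, with $(\theta,y,\theta')$ fixed, gives
\begin{equation}\label{e.transverse}
F^-\not\subset T\Sigma^-\text{ at }(0,\theta,y)
\quad\Longrightarrow\quad\partial_\theta\in F^+\text{ at }(0,\theta',y).
\end{equation}
The same holds with the signs interchanged.

\subsection{Reductivity}

\begin{lemma}\label{l.isotropic}
If $F$ is $G^0$-invariant and isotropic then $F^\pm$ is tangent to $\Sigma^\pm$.
\end{lemma}

\begin{proof}
Suppose $F^-$ is not tangent to $\Sigma^-$ on some open set, and let $\xi$ be a smooth section of $F^-$ with $dL(\xi)=1$. By \eqref{e.transverse} and isotropy, $F^+$ is tangent to $\Sigma^+$ on an open set. Near that set, $dL=L\beta$ on $F^+$, for some smooth $1$-form $\beta$.

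By \eqref{e.DS} and \eqref{e.orders}, the vector $DS(\xi)/\Theta_L\in F^+$ equals $\partial_\theta+O(L)$. Evaluating $dL$ on it, we get
$$
1/\Theta_L=L\,\beta(\partial_\theta)+O(L^2).
$$
The left hand side has exact order $L^{5/3}$. Dividing by $L$ and letting $k\to\infty$, we find that $\beta(\partial_\theta)$ vanishes on an open subset of $\Sigma^+$. But then the right hand side is $O(L^2)$, a contradiction. The proof for $F^+$ is symmetric.
\end{proof}

\begin{lemma}\label{l.reductive}
The group $G$ is reductive.
\end{lemma}

\begin{proof}
Suppose the Lie algebra $\mathfrak u$ of the unipotent radical is not zero. Let $I$ be the last non-zero term of the sequence $\mathfrak u^j\RR^{2n}$, $j\ge1$. It is contained in $\mathfrak u\RR^{2n}$ and is annihilated by $\mathfrak u$, so it is isotropic. It is canonically determined by $\fg$. So it defines a piecewise analytic subbundle of $V$, invariant under the flow and under the flip.

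An invariant subbundle is the sum of its stable and unstable parts, and the flip exchanges them. So the unstable part is non-zero almost everywhere. By continuity along $W^u(w)$, there is a non-zero $\xi\in I^-$ at $z^-$ tangent to $W^u(w)$. Its flip $\xi'$ belongs to $I^+$ at $z^+$.

By Lemma~\ref{l.isotropic}, $\xi=(0,\delta\theta,\delta s,\delta p)$, and we may extend $\xi$ and $\xi'$ to smooth sections of $I^-$ and $I^+$ whose first components are $O(L)$. Take the points of $U_k$ with parameters $(\theta_0,y_0,\theta_0)$. At these points
$$
DS(\xi)=\big(O(L),\ O(L^{-2/3}),\ (\delta s,\delta p)+o(1)\big).
$$
Since $I^+$ is isotropic, $\omega(DS(\xi),\xi')=0$. Letting $k\to\infty$, we obtain
$$
\omega_Y\big((\delta s,\delta p),(\delta s,-\delta p)\big)=0,
$$
that is, $\delta p(\delta s)=0$. But $\delta p(\delta s)\ge Q(\xi)>0$.
\end{proof}

\subsection{A symplectic factor}

The algebra in the next proof is a form of the classical study of linear Lie algebras that contain elements of minimal rank.

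\begin{proof}[Proof of Proposition~\ref{p.factor}]
By Lemma~\ref{l.reductive}, $\RR^{2n}$ is a sum of irreducible $G^0$-invariant subspaces. Choose one of them, $F$, such that $F^-$ is not tangent to $\Sigma^-$ at $z^-$. By Lemma~\ref{l.isotropic} it is not isotropic. So, being irreducible, it is symplectic.

Let $A_k\in G^0$ be the matrix of $DS$ at the point of $U_k$ with parameters $(\theta_0,y_0,\theta_0)$. By \eqref{e.DS} and \eqref{e.orders}, both $\|A_k\|$ and $\|A_k\mid F\|$ have order $L^{-5/3}$, and all $2\times2$ minors of $A_k$ are $O(L^{-5/3})$. So the second singular value of $A_k$ is bounded.

By Mostow~\cite{Mo}, $G$ is self-adjoint for some inner product, and then $\log(A_k^*A_k)\in\fg$. Normalizing and passing to a limit, we obtain a diagonalizable $h\in\fg$ with exactly one positive eigenvalue, equal to $1$, whose eigenvector $e_+$ lies in $F$. Since $h$ belongs to $\fsp(2n,\RR)$ and preserves $F$, it has exactly one other non-zero eigenvalue, equal to $-1$, with eigenvector $e_-\in F$.

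Identify $\fsp(2n,\RR)$ with $\Sym^2\RR^{2n}$, where the product $ab$ acts by $x\mapsto\omega(a,x)b+\omega(b,x)a$. Let $\fg_j$ be the eigenspaces of $\operatorname{ad}h$ on $\fg$. Then $\fg_{-2}\subset\RR e_-^2$, and $\fg_{-1}=e_-N$ for some subspace $N$ of $\{e_+,e_-\}^\omega$. Suppose $\fg_{-2}=0$. Then $[\fg_{-1},\fg_{-1}]=0$, which means that $N$ is isotropic. It follows that $\RR e_+\oplus N$ is isotropic and is the $\fg$-module generated by $e_+$. This is impossible, because that module is $F$. So $e_-^2\in\fg$, and then $a^2\in\fg$ for every $a$ in the orbit $G^0e_-$.

Let $F'\subset F$ be a maximal subspace containing $e_-$ such that $\Sym^2F'\subset\fg$. If $a\in G^0e_-$ is not $\omega$-orthogonal to $F'$ then $[a^2,\Sym^2F']=aF'$, so $a\in F'$ by maximality. Thus the orbit is contained in $F'\cup(F')^\omega$. It is a connected analytic manifold, so it is contained in one of these two subspaces. It spans $F$, which is symplectic. Hence $F'=F$.
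\end{proof}

\begin{lemma}\label{l.integrable}
For $F$ as in Proposition~\ref{p.factor}, the distributions $F^\pm$ are integrable.
\end{lemma}

\begin{proof}
Let $F_1,\dots,F_j$ be the images of $F$ under $G$. They are mutually $\omega$-orthogonal, since each is irreducible and is invariant under the $\fsp$ of the other ones. They define a piecewise analytic invariant unordered family of distributions.

The Lie bracket gives tensors $\Lambda^2F_i\to F_i^\omega$, which we extend to $\Lambda^2V$ by means of the symplectic projections onto the $F_i$. Their sum is a piecewise analytic invariant tensor field, so it is annihilated by $\fg\supset\fsp(F_i)$. Hence the $i$th tensor has the form $\omega\otimes\zeta_i$, for some vector $\zeta_i$. The finite set $\{\zeta_i\}$ is invariant under the flow. By recurrence, the norms of the iterates of a non-zero $\zeta_i$ could neither grow nor decay exponentially. Since no exponent vanishes, all $\zeta_i$ are zero. The conclusion passes to $F^\pm$ by analytic continuation.
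\end{proof}

\section{Proof of the main theorem}\label{s.proof}

Let $F$ be the subspace constructed in Proposition~\ref{p.factor}, and put $K=F^\omega$. We are going to show that $K=\{0\}$.

Shrinking the box, we may assume that $F^-$ is nowhere tangent to $\Sigma^-$. By \eqref{e.transverse}, $\partial_\theta\in F^+$ along $\Sigma^+$. Since $F^+$ is symplectic, it is not tangent to $\Sigma^+$, and so $\partial_\theta\in F^-$ along $\Sigma^-$ as well. Consequently $K^\pm$ is tangent to $\Sigma^\pm$, and there it projects injectively onto a symplectic subspace of $T_yY$.

Let $\xi=(a,b,w)$ be a smooth section of $K^-$. Then $a=L\beta+O(L^2)$, where $\beta$ is a function on $\Sigma^-$.

\begin{lemma}\label{l.circle}
Along $\Sigma^-$ we have
\begin{equation}\label{e.kappa}
d\kappa(w)=\tfrac23\kappa\beta .
\end{equation}
Moreover, along $\Sigma^\pm$ the subspaces $K^\pm$ and $F^\pm$ do not depend on $\theta$.
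\end{lemma}

\begin{proof}
Fix $(\theta,y)$, and let $B(L)=b+\Theta_La+\Theta_yw$ be the second component of $DS(\xi)$ at $(L,\theta,y)$. The first component tends to $0$ and the third tends to $w$. By Proposition~\ref{p.passage}(2),
$$
L^{2/3}B(L)\to d\kappa(w)-\tfrac23\kappa\beta,
$$
and the derivative of the left hand side with respect to $\log L$ tends to zero.

Let $L$ be given by \eqref{e.turn}. Then $DS(\xi)\in K^+$. Since $\partial_\theta\notin K^+$, the numbers $B(L)$ remain bounded as $k\to\infty$. This proves \eqref{e.kappa}. It follows that $B'(L)=o(L^{-5/3})$.

As $\theta'$ ranges over its interval, with $k$ fixed, $L$ ranges over an interval of length $O(L^{5/3})$. So $B(L)$ varies by $o(1)$. Therefore the limit of $DS(\xi)$ as $k\to\infty$, which is the vector of $K^+$ at $(0,\theta',y)$ that projects to $w$, does not depend on $\theta'$. These vectors span $K^+$. So $K^+$, and hence its symplectic orthogonal $F^+$, do not depend on $\theta'$. The same argument applies to $S^{-1}$.
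\end{proof}

\begin{lemma}\label{l.beta}
The function $\beta$ vanishes.
\end{lemma}

\begin{proof}
Since $\partial_\theta\in F^-$ along $\Sigma^-$, we may write $\partial_\theta=\zeta_1+L\zeta_2$, where $\zeta_1$ and $\zeta_2$ are smooth sections of $F^-$ and $K^-$. Let $\zeta$ be a section of $F^-$ with $dL(\zeta)=1$. Along $\Sigma^-$,
$$
[\partial_\theta,\zeta]=[\zeta_1,\zeta]-\zeta_2 .
$$
The two brackets belong to $F^-$, by Lemmas~\ref{l.circle} and~\ref{l.integrable}. So $\zeta_2=0$ along $\Sigma^-$. Hence, up to sign and to $O(L^\infty)$,
$$
a=\omega(\partial_\theta,\xi)=L\,\omega(\zeta_2,\xi)=O(L^2). \qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.dense}]
The flow is tame hyperbolic by Lemma~\ref{l.tame}. By \eqref{e.kappa} and Lemma~\ref{l.beta}, $d\kappa(w)=0$ identically along $\Sigma^-$, for every section $\xi$ of $K^-$. The point $y_0$ lies on the zero section of $T^*X$, where $\kappa=c_1(1-|p|^2)^{1/3}$ is critical. Differentiating the identity at $y_0$, we see that $w$ is in the kernel of the Hessian of $\kappa$. This kernel is the Lagrangian subspace $\{\delta p=0\}$.

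So the projection of $K^-$ to $T_{y_0}Y$ is both symplectic and isotropic. Therefore $K=\{0\}$, and $\fg=\fsp(2n,\RR)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.wp}]
If $m=1$ there is only one positive exponent. If $m\ge2$, combine Theorems~\ref{t.criterion} and~\ref{t.dense}.
\end{proof}

\end{document}
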